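\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\title[Euler--Riesz equations with a vacuum boundary]{The vacuum free boundary problem for the pressureless Euler--Riesz equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pressureless Euler--Riesz equations for a gas surrounded by vacuum, in every dimension $d\ge2$ and for all repulsive kernels $|x|^{-\alpha}$ with $d-2<\alpha<d$. We prove local existence and uniqueness of solutions that are smooth up to the free boundary. The data may be large and rotational, and the initial domain may be any smoothly embedded ball. With damping, solutions close to an expanding ball are global and approach the fractional Barenblatt profile, with all derivatives of the flow, at every rate $t^{-\beta}$ with $\beta<2/(d+2)$. Without damping, every datum gives a global solution once a sufficiently fast uniform expansion is added to its velocity.
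\end{abstract}

\maketitle

\section{Introduction}
This paper concerns a bounded body of pressureless gas which moves in vacuum under its own Riesz repulsion:
\begin{equation}\label{ER}
\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho u)=0, && x\in\Omega(t),\quad t>0,\\
&\pa_tu+u\cdot\nabla u=-\gamma u-\nabla K\star\rho, && x\in\Omega(t),\quad t>0,
\end{aligned}
\end{equation}
with $(\rho,u,\Omega)|_{t=0}=(\rho_0,u_0,\Omega_0)$. The density $\rho$ vanishes outside the domain $\Omega(t)\subset\R^d$, which is carried by the velocity $u$. We assume throughout that
\[
d\ge2,\qquad K(x)=\frac1{\alpha|x|^{\alpha}},\qquad d-2<\alpha<d,\qquad \mu:=\frac{\alpha+2-d}2\in(0,1).
\]
Thus $K\star$ is a positive multiple of $(-\Delta)^{\mu-1}$. Let $B$ be the open unit ball, and put
\[
w(a):=1-|a|^2,\qquad \omega:=c_\omega w_+^\mu ,
\]
with $c_\omega>0$ chosen so that $-\nabla K\star\omega(a)=a$ in $B$ (see Lemma \ref{DKK}). This is the Barenblatt profile of the equation $\pa_t\rho=\nabla\cdot(\rho\nabla K\star\rho)$ \cite{BIK,CV}. By scaling space and time, we may assume that $\gamma\in\{0,1\}$ and $\int\rho_0=\int\omega$.

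System \eqref{ER} is the mean-field limit of Newtonian particles with monokinetic data \cite{Ser}. Choi and Jeong \cite{CJe} proved local well-posedness for everywhere positive densities. Choi and Jung \cite{CJ} obtained global solutions and decay for the damped system near a positive constant state, and Chi, Shou and Xu \cite{CSX} extended this to critical spaces. When a local pressure is added, there are global solutions with small density and dispersive velocity \cite{CJL,DD}, and a stability theory for finite-energy solutions \cite{CCCY}. Steady states with a vacuum boundary are studied in \cite{CDWZ} for the Navier--Stokes--Riesz system, which has both pressure and viscosity. To our knowledge, even local well-posedness has remained open for the free boundary problem \eqref{ER}. Here the nonlocal force is the principal term: unlike the Coulomb force it loses derivatives, and it degenerates at the boundary. For a local pressure the analogous question is the physical vacuum problem, solved in \cite{CS,JM,IT}.

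We call $(\rho_0,u_0,\Omega_0)$ \emph{admissible} if $\overline\Omega_0$ is the image of $\overline B$ under a smooth embedding and
\begin{equation}\label{adm}
u_0,\ \rho_0^{1/\mu}\in C^\infty(\overline\Omega_0),\qquad \rho_0>0\ \text{ in }\Omega_0,\qquad \rho_0=0\ \text{ and }\ \nabla\rho_0^{1/\mu}\ne0\ \text{ on }\pa\Omega_0 .
\end{equation}
So $\rho_0$ vanishes to the same order as $\omega$. A \emph{smooth solution} is one whose flow is a family of embeddings of $\overline\Omega_0$, jointly smooth in space and time, which transports $\rho_0$ to $\rho(t)$. Such a solution satisfies \eqref{adm} at every time. Our first result is the following.

\begin{theorem}\label{T1}
Let $\gamma\in\{0,1\}$. For every admissible datum there is $T>0$ such that \eqref{ER} has a unique smooth solution on $[0,T]$. The restriction of $\nabla K\star\rho(t)$ to $\Omega(t)$ belongs to $C^\infty(\overline{\Omega(t)})$.
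\end{theorem}

Every admissible density is the push-forward $(X_0)_\#\omega$ by a smooth embedding $X_0$ of $\overline B$ (Lemma \ref{Moser}). Let $X(a,t)$ be the position at time $t$ of the particle that starts from $X_0(a)$. Our second result describes global solutions in terms of $X$.

\begin{theorem}\label{T2}
\leavevmode
\begin{enumerate}
\item[(i)] (Damped case) Let $\gamma=1$, $R_0>0$ and $R_1\in\R$. There are $k_0\in\mathbb N$ and $\varepsilon_0>0$ such that the solution is global whenever
\[
\|X_0-R_0\,\id\|_{C^{k_0}(\overline B)}+\|u_0\circ X_0-R_1\,\id\|_{C^{k_0}(\overline B)}\le\varepsilon_0 .
\]
In that case there are $x_\infty\in\R^d$ and a diffeomorphism $Y_\infty$ of $\overline B$ with $(Y_\infty)_\#\omega=\omega$ such that, for $\bar R(t):=(1+(\alpha+2)t)^{1/(\alpha+2)}$, all $k\in\mathbb N$ and all $\beta<\frac2{d+2}$,
\[
\Big\|\frac{X(t)-x_\infty}{\bar R(t)}-Y_\infty\Big\|_{C^k(\overline B)}+\Big\|\frac{\pa_tX(t)}{\bar R'(t)}-Y_\infty\Big\|_{C^k(\overline B)}\le C_{k,\beta}(1+t)^{-\beta},\qquad t\ge0.
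\]
\item[(ii)] (Undamped case) Let $\gamma=0$ and let $(\rho_0,u_0,\Omega_0)$ be any admissible datum. For all sufficiently large $\Lambda$, the solution with datum $(\rho_0,u_0+\Lambda x,\Omega_0)$ is global. Moreover, $X(t)/(1+\Lambda t)$ converges in $C^\infty(\overline B)$ to an embedding $Y_\infty$ with $\|Y_\infty-X_0\|_{C^k}\le C_k/\Lambda$.
\end{enumerate}
\end{theorem}

\begin{remark}
In case (i) the rescaled free boundary converges smoothly to a sphere, and
\[
\rho(X(a,t),t)=\bar R(t)^{-d}\,\omega(Y_\infty(a))\big(1+O(t^{-\beta})\big)
\]
uniformly in $a\in B$. The threshold $2/(d+2)$ does not depend on $\alpha$; it comes from the ellipsoidal modes of the linearized equation. In case (ii), by contrast, the gas nearly keeps its initial shape. For a local pressure, results of type (i) go back to Luo and Zeng \cite{LZ}, and results of type (ii) to \cite{HJ,PHJ}.
\end{remark}

\begin{remark}
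We do not treat data of limited regularity, domains of other topological type, or the endpoint $\beta=2/(d+2)$. Uniqueness is asserted among smooth solutions.
\end{remark}

The proofs rest on the two ideas of Choi and Jung \cite{CJ}. The first, which originates in \cite{CJe}, is to measure density and velocity in norms whose orders differ by a fraction, so that the highest-order terms cancel. In Lagrangian terms, $X$ must have $\mu$ more derivatives than $\pa_tX$. The second is to add a cross term to a low-order energy, so that the damping also dissipates the Riesz force, and then to transfer the decay to higher norms.

The tools used for this in \cite{CJ}, namely Fourier multipliers and the weight $1/\rho$, are not available at a vacuum boundary. Our substitute is an exact algebraic property of the weight $\omega$: the multilinear terms that make up the Riesz force map polynomials to polynomials, with control of the degree (Lemma \ref{band}). The degree can therefore play the role of frequency, and the force can be paralinearized in the spirit of Bony, with no distinction between normal and tangential derivatives. A second difficulty is that the linearized force has an indefinite kernel when $d\ge2$, as observed in \cite{CHSV}, and does not control relabelings of the particles. We recover coercivity from a nonlocal Korn inequality and Kelvin's circulation law.

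We write $f\ls g$ if $f\le Cg$, and $f\approx g$ if also $g\ls f$. Constants may depend on $d$, $\alpha$ and a reference embedding. Dependence on the order $m$ of a norm is shown by a subscript. Functions on $\overline B$ are smooth unless otherwise stated, and $(\nabla X)_{ij}=\pa_jX_i$.

Section \ref{S2} sets up the polynomial calculus. Section \ref{S3} contains the energy estimates and the proof of Theorem \ref{T1}, and Section \ref{S4} the proof of Theorem \ref{T2}. The commutator estimates are proved in Appendix \ref{A}.

\section{Preliminaries}\label{S2}
Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ be the inner product and norm of $L^2(B,\omega\,da)$. Let $\cP_n$ be the space of polynomials of degree at most $n$, scalar or vector valued, and $S_n$ the orthogonal projection onto it. With $S_{-1}=0$, set
\[
\Pi_n:=S_n-S_{n-1},\qquad N:=\sum_{n\ge0}(1+n)\Pi_n,\qquad \|f\|_m:=\|N^mf\|,\qquad m_0:=d+11 .
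\]
Markov's inequality on the ball says that $\|\nabla f\|_{L^\infty}\le n^2\|f\|_{L^\infty}$ for $f\in\cP_n$. Hence $|f|\ge\frac12\|f\|_{L^\infty}$ on a set of $\omega$-measure at least $c(1+n)^{-2(d+1)}$, and $\|f\|_{C^k}\le C_k(1+n)^{2k+d+1}\|f\|$. For general $f$ this gives
\begin{equation}\label{Markov}
\|\Pi_nf\|_{C^2}\ls(1+n)^{-6}\|f\|_{m_0},\qquad \|f-S_nf\|_{C^2}\ls(1+n)^{-5}\|f\|_{m_0},\qquad \|f\|_{C^2}\ls\|f\|_{m_0}.
\end{equation}
Conversely, $\|f\|_k\le C_k\|f\|_{C^{k+1}}$ by Jackson's approximation theorem. So the norms $\|\cdot\|_m$ define the topology of $C^\infty(\overline B)$. The same is true if $\omega$ is replaced by $w^{\mu-1}$.

To measure the extra $\mu$ derivatives we use
\[
Df(a,b):=\frac{f(a)-f(b)}{|a-b|},\quad d\nu:=\frac{\omega(a)\omega(b)}{2|a-b|^{\alpha}}\,da\,db,\quad [f]^2:=\int|Df|^2d\nu,\quad \|f\|_V^2:=\|f\|^2+[f]^2 .
\]
Since $\alpha<d$, we have $\int|f(b)|^2d\nu\ls\|f\|^2$, and therefore
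\begin{equation}\label{mult}
[hf]\le\|h\|_{L^\infty}[f]+C\|\nabla h\|_{L^\infty}\|f\| .
\end{equation}
For an embedding $X$ of $\overline B$, define the force and its linearization $L_X=-F'[X]$ as functionals:
\[
\la F[X],\zeta\ra:=-\int\nabla K(DX)\cdot D\zeta\,d\nu,\qquad \la L_X\eta,\zeta\ra:=\int\nabla^2K(DX)D\eta\cdot D\zeta\,d\nu .
\]
We identify a functional with its formal expansion in the ranges of the $\Pi_n$, so that $N^m$ acts on it. In the interior of $X(B)$ the field $\nabla K\star X_\#\omega$ is a principal value integral. Symmetrizing it gives
\begin{equation}\label{Euler}
\la F[X],\zeta\ra=-\la(\nabla K\star X_\#\omega)\circ X,\zeta\ra,\qquad \zeta\in C_c^\infty(B).
\end{equation}
If $|DX|$ and $|DX'|$ lie in a fixed compact subset of $(0,\infty)$, then
\begin{equation}\label{form}
|\la L_X\eta,\zeta\ra|\ls[\eta][\zeta],\qquad |\la(L_X-L_{X'})\eta,\zeta\ra|\ls\|X-X'\|_{C^1}[\eta][\zeta].
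\end{equation}

The following orthogonality property is the basis of the paper.

\begin{lemma}\label{band}
Let $k$ be odd, and let $f_1,\dots,f_k$ be scalar polynomials whose degrees add up to at most $n$. If $g$ is a polynomial orthogonal to $\cP_n$, then $\int Df_1\cdots Df_k\,Dg\,d\nu=0$.
\end{lemma}
\begin{proof}
Write $a=y+t\theta$ and $b=y+t'\theta$ with $\theta\in\mathbb S^{d-1}$ and $y\perp\theta$, and put $\ell^2=1-|y|^2$. Then $da\,db=\frac12|t-t'|^{d-1}dt\,dt'dy\,d\theta$. Since $k+1$ is even, the integral is a multiple of $\iint J\,dy\,d\theta$, where
\[
J=\iint_{(-\ell,\ell)^2}c(y,t,t')\,\big(g(a)-g(b)\big)\frac{\operatorname{sgn}(t-t')}{|t-t'|^{2\mu}}(\ell^2-t^2)^\mu(\ell^2-t'^2)^\mu\,dt\,dt'
\]
and $c=\prod_i\frac{f_i(a)-f_i(b)}{t-t'}$. For fixed $\theta$, the function $c$ is a polynomial in $(y,t,t')$ of degree at most $n-1$, symmetric in $t$ and $t'$.

Suppose first that $\mu<1/2$. The function
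\[
\Phi_j(z)=z^j(z-t)^{-2\mu}(z-\ell)^\mu(z+\ell)^\mu
\]
is holomorphic outside $[-\ell,\ell]$ and equals $z^j(1-t/z)^{-2\mu}(1-\ell^2/z^2)^\mu$ for large $z$. Let $T_j$ be the coefficient of $z^{-1}$ in its Laurent series. It is a homogeneous polynomial of degree $j+1$ in $(t,\ell)$, even in $\ell$. Hence it is a polynomial of degree at most $j+1$ in $(y,t)$. Shrinking a large circle onto $[-\ell,\ell]$ gives
\[
\int_{-\ell}^\ell\frac{\operatorname{sgn}(t-t')}{|t-t'|^{2\mu}}(\ell^2-t'^2)^\mu\,t'^j\,dt'=\frac{\pi}{\sin\pi\mu}\,T_j .
\]
Let $h$ be obtained from $c$ by replacing each power $t'^j$ with $T_j$. By the symmetry of $c$,
\[
J=\frac{2\pi}{\sin\pi\mu}\int_{-\ell}^\ell g(a)\,h(y,t)\,(\ell^2-t^2)^\mu\,dt .
\]
For fixed $c$ and $g$ both sides are analytic in $\mu\in(0,1)$, so this identity holds for all such $\mu$. As a function of $a$, $h$ belongs to $\cP_n$. Thus $\int J\,dy$ is a multiple of $\la g,h\ra=0$.
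\end{proof}

For $\sigma>-1$ put $p^\sigma_{n,l}(a):=V_l(a)P_n^{(\sigma,d/2+l-1)}(2|a|^2-1)$. Here $P_n^{(\cdot,\cdot)}$ is a Jacobi polynomial, and $V_l$ runs through an orthogonal basis of the homogeneous harmonic polynomials of degree $l$. The $p^\sigma_{n,l}$ with $2n+l\le k$ form a basis of $\cP_k$ which is orthogonal in $L^2(B,w^\sigma)$.

\begin{lemma}[{\cite[Theorem 3]{DKK}}]\label{DKK}
In $B$ we have
\[
(-\Delta)^\sigma(w_+^\sigma p^\sigma_{n,l})=g^\sigma_{n,l}\,p^\sigma_{n,l},\qquad g^\sigma_{n,l}:=\frac{4^\sigma\,\Gamma(n+1+\sigma)\,\Gamma(n+l+\frac d2+\sigma)}{n!\,\Gamma(n+l+\frac d2)} .
\]
\end{lemma}
The cited theorem covers $\sigma>0$. When tested against a function in $C_c^\infty(B)$, both sides are holomorphic in $\operatorname{Re}\sigma>-1$, so the formula holds for $\sigma>-1$.

Let $P$ be the orthogonal projection onto the closure of the polynomial gradient fields, and let $Q:=I-P$. The next lemma is the analogue of the spectral analysis of the porous medium equation in \cite{Seis}.

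\begin{lemma}\label{spec}
\leavevmode
\begin{enumerate}
\item[(i)] The $\Pi_n$ are also orthogonal projections for $\|\cdot\|_V$, and $\|f\|_V\ls\|f\|_\mu$.
\item[(ii)] $P$ commutes with every $\Pi_n$, and $\|P\eta\|_V\ls\|\eta\|_V$.
\item[(iii)] $F[\id]=\id$. The operator $A:=I+L_\id$ satisfies $\la A\eta,\eta\ra\approx\|P\eta\|_V^2$. If $\int\eta\,\omega\,da=0$, then
\[
\la A\eta,\eta\ra\ge\lambda_*\|P\eta\|^2,\qquad \lambda_*:=\frac{2(\alpha+2)}{d+2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\omega(a)\omega(b)|Df|^2=|D(\omega f)|^2-D\omega\,D(\omega f^2)$. Integrating against $|a-b|^{-\alpha}$ over $\R^{2d}$ shows that $[f]^2$ is a positive multiple of $\la(-\Delta)^\mu(\omega f)-f(-\Delta)^\mu\omega,f\ra$. By Lemma \ref{DKK}, this form is diagonal in the basis $p^\mu_{n,l}$, with eigenvalues proportional to $g^\mu_{n,l}-g^\mu_{0,0}$. Let $E_{n,l}$ be the projection onto the span of the $p^\mu_{n,l}$, acting componentwise on vector fields. Stirling's formula gives
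\[
\|f\|_V^2\approx\sum e_{n,l}\|E_{n,l}f\|^2,\qquad e_{n,l}:=(n+1)^\mu(n+l+1)^\mu ,
\]
and (i) follows.

(ii) The operator
\begin{equation}\label{Jac}
\mathcal Jq:=-w^{1-\mu}\nabla\cdot(w^\mu\nabla q)=-w\Delta q+2\mu\,a\cdot\nabla q
\end{equation}
is symmetric in $L^2(B,w^{\mu-1})$ and triangular on the functions $|a|^{2n}V_l$. Hence $q_{n,l}:=p^{\mu-1}_{n,l}$ is an eigenfunction, with eigenvalue $j_{n,l}=2\mu l+4n(n+l+\mu+\frac d2-1)$. In particular the fields $\nabla q_{n,l}$, $(n,l)\ne(0,0)$, are mutually orthogonal.

If $\zeta\in\cP_k$, then $\nabla\cdot(w^\mu\zeta)\in w^{\mu-1}\cP_{k+1}$. An integration by parts therefore shows that $\nabla q_{n,l}$ lies in the range of $\Pi_{2n+l-1}$. So $P$ commutes with the $\Pi_n$. The components of $\nabla q_{n,l}$ contain only spherical harmonics of degrees $l\pm1$, so $\nabla q_{n,l}$ even lies in the range of $E_{n,l-1}+E_{n-1,l+1}$ (terms with a negative index are omitted). Let $P_{n,l}$ be the projection onto the span of the $\nabla q_{n,l}$. The weights $e_{n,l}$ are comparable at neighboring indices, and so
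\[
\|P\eta\|_V^2\ls\sum e_{n,l}\|P_{n,l}\eta\|^2\ls\|\eta\|_V^2 .
\]
This proves (ii). Applied to $P\eta$, it also shows that the middle sum is comparable to $\|P\eta\|_V^2$.

(iii) Let $\eta$ be a polynomial. By Lemma \ref{band}, $F[\id]$ and $L_\id\eta$ are polynomials, so they are determined by test functions in $C_c^\infty(B)$. Now \eqref{Euler} gives $F[\id]=\id$. Differentiating \eqref{Euler} along $\id+\epsilon\eta$, and using $\nabla^2K\star\omega=-I$ in $B$, we obtain
\[
A\eta=-\nabla K\star\nabla\cdot(\omega\eta).
\]
Thus $AQ=0$. By \eqref{Jac} and Lemma \ref{DKK}, $A\nabla q_{n,l}=\lambda_{n,l}\nabla q_{n,l}$ with $\lambda_{n,l}$ proportional to $j_{n,l}\,g^{\mu-1}_{n,l}\approx e_{n,l}$. Hence $\la A\eta,\eta\ra\approx\|P\eta\|_V^2$.

The fields $\nabla q_{0,1}$ are the constants, which $L_\id$ annihilates, so $\lambda_{0,1}=1$. In Pochhammer's notation,
\[
\lambda_{n,l}=\frac{j_{n,l}}{2\mu}\,\frac{(\mu)_n}{n!}\,r_{n+l},\qquad r_k:=\frac{(\frac d2+\mu)_{k-1}}{(\frac d2+1)_{k-1}} .
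\]
The sequence $\lambda_{0,k}=kr_k$ is increasing, because $\frac d2-1+(k+1)\mu>0$. Moreover $\lambda_{0,2}=\lambda_*<2$. For $n\ge1$ we have $\lambda_{n,l}\ge2(n+l)r_{n+l}\ge2$. This proves the last assertion.
\end{proof}

We measure circulation by the bilinear map
\[
\cC(X,U):=Q\big((\nabla X)^TU\big).
\]
The identity $(\nabla X)^TU+(\nabla U)^TX=\nabla(X\cdot U)$, together with \eqref{mult} and Lemma \ref{spec}, gives
\begin{equation}\label{anti}
\cC(X,U)=-\cC(U,X),\qquad \|\cC(X,U)\|_V\ls\|X\|_{m_0}\|U\|_V .
\end{equation}

We end this section with a weighted form of Moser's construction \cite{Mo}.

\begin{lemma}\label{Moser}
If $\rho_0$ is admissible and $\int\rho_0=\int\omega$, then $\rho_0=(X_0)_\#\omega$ for a smooth embedding $X_0$ of $\overline B$.
\end{lemma}
\begin{proof}
Take any diffeomorphism $\Psi:\overline B\to\overline\Omega_0$. By \eqref{adm}, $\rho_0=\Psi_\#(h\omega)$ with $h$ smooth and positive on $\overline B$. The function $w(h-1)$ is orthogonal to the constants in $L^2(B,w^{\mu-1})$. Expanding it in the $q_{n,l}$, we find a smooth solution of $\mathcal Jq=w(h-1)$. By \eqref{Jac}, $a\cdot\nabla q=0$ on $\pa B$ and $\nabla\cdot(\omega\nabla q)=(1-h)\omega$. So the flow $\Phi_t$ of $\nabla q/(1-t+th)$ preserves $\overline B$ and carries $\omega$ to $(1-t+th)\omega$. Take $X_0=\Psi\circ\Phi_1$.
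\end{proof}

\section{Local well-posedness for the free boundary problem}\label{S3}
By \eqref{Euler} and Lemma \ref{Moser}, the Lagrangian form of \eqref{ER} is
\begin{equation}\label{Lag}
\pa_t^2X+\gamma\pa_tX=F[X],\qquad (X,\pa_tX)|_{t=0}=(X_0,U_0),\qquad U_0:=u_0\circ X_0 .
\end{equation}

\subsection{A priori estimates}
We begin with the Korn inequality.

\begin{lemma}\label{Korn}
Let $X_*$ be a smooth embedding of $\overline B$. There are $\delta_*,c_*,C_*>0$ such that $|DX|\ge c_*$ for every $X$ in
\[
\cU:=\{X\in C^\infty(\overline B;\R^d):\|X-X_*\|_{m_0}\le\delta_*\},
\]
and such that, for all $X,X'\in\cU$ and all $\eta$,
\[
\la L_{X'}\eta,\eta\ra+C_*\big(\|\eta\|^2+\|\cC(X,\eta)\|_V^2\big)\ge c_*\|\eta\|_V^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{Markov}, \eqref{form} and \eqref{anti}, it suffices to consider $X=X'=X_*$. By Lemma \ref{spec} (ii), $(\nabla X)^T\eta=\nabla q+\cC(X,\eta)$ with $q$ smooth and $\int q\,\omega\,da=0$. In view of \eqref{mult}, \eqref{form} and Young's inequality, it is then enough to prove
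\begin{equation}\label{Gar}
c[\eta]^2\le\la L_X\eta,\eta\ra+C\|\eta\|^2\qquad\text{for }\eta=(\nabla X)^{-T}\nabla q .
\end{equation}

\noindent$\diamond$ (Local estimate) We show that each $a_0\in\overline B$ has a neighborhood such that \eqref{Gar} holds for all $q$ supported in it. There is a local diffeomorphism $\Psi$ which fixes $a_0$, preserves $B$ near $a_0$, and makes $O:=\nabla(X\circ\Psi)(a_0)$ orthogonal. For $a_0\in B$ an affine map will do. For $a_0\in\pa B$, let $H$ be the tangent half-space of $B$ and choose an orthogonal matrix $O$ with $OH=\nabla X(a_0)H$. The linear map $\nabla X(a_0)^{-1}O$ preserves $H$, and we obtain $\Psi$ by conjugating it with a chart that flattens $\pa B$. Replacing $(X,\eta)$ by $(O^TX,O^T\eta)$, we may assume $O=I$.

We have $(\omega\circ\Psi)|\det\nabla\Psi|=h\omega$ with $h$ smooth and positive. Given $\vartheta>0$, take a ball $U$ centered at $a_0$ on which $|\nabla(X\circ\Psi)-I|+|h-h(a_0)|\le\vartheta$. Suppose that $\tilde q=q\circ\Psi$ is supported in the concentric ball of half the radius. Then $\eta\circ\Psi=(I+M)\nabla\tilde q$, where $M$ is smooth and $|M|\ls\vartheta$ on $U$.

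In the double integrals below, pairs with a point outside $U$ (for $\nabla\tilde q$) or outside $\Psi(U)$ (for $\eta$) contribute at most $C_\vartheta\|\eta\|^2$. For the other pairs we change variables by $\Psi$ and argue as in \eqref{mult} and \eqref{form}. This gives
\begin{align*}
\la L_X\eta,\eta\ra&\ge h(a_0)^2\la L_\id\nabla\tilde q,\nabla\tilde q\ra-C\vartheta[\nabla\tilde q]^2-C_\vartheta\|\eta\|^2,\\
[\eta]^2&\le C[\nabla\tilde q]^2+C_\vartheta\|\eta\|^2,
\end{align*}
with $C$ independent of $\vartheta$. By Lemma \ref{spec} (iii), $\la L_\id\nabla\tilde q,\nabla\tilde q\ra\ge c[\nabla\tilde q]^2-\|\nabla\tilde q\|^2$. Taking $\vartheta$ small proves the local estimate.

\noindent$\diamond$ (Summation) Take finitely many smooth $\chi_j$, supported in such neighborhoods, with $\sum\chi_j^2=1$ on $\overline B$. Since $1-\sum\chi_j(a)\chi_j(b)=\frac12\sum(\chi_j(a)-\chi_j(b))^2$, we have
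\[
\Big|\sum_jD(\chi_j\eta)\otimes D(\chi_j\eta)-D\eta\otimes D\eta\Big|\ls|\eta(a)||\eta(b)| .
\]
So each of the forms $[\eta]^2$ and $\la L_X\eta,\eta\ra$ equals the sum of its values at the $\chi_j\eta$, up to $O(\|\eta\|^2)$.

Next, $\omega(a)\omega(b)\ls\omega(b+t(a-b))$ for $0\le t\le1$. Integrating $\nabla q$ along segments therefore gives $[q]\ls\|\nabla q\|$. Also $\|q\|\ls[q]$, because $q$ has mean zero. Thus $\eta_j:=(\nabla X)^{-T}\nabla(\chi_jq)$ satisfies $\|\eta_j-\chi_j\eta\|_V\ls\|q\|_V\ls\|\eta\|$. Summing the local estimates for the $\eta_j$ and using Young's inequality, we obtain \eqref{Gar}.
\end{proof}

The proof of the following commutator estimates is postponed to Appendix \ref{A}.

\begin{lemma}\label{comm}
Let $m\ge2$ be an integer, $s:=m-1+\mu$, and $X=\id+\xi\in\cU$. Then
\begin{enumerate}
\item[(i)] $\|N^m(F[X]-\id)+L_XN^m\xi\|\le C_m\|N^s\xi\|_V$,
\item[(ii)] $\|N^m\cC(X,U)-\cC(X,N^mU)-\cC(N^m\xi,U)\|_V\le C_m\big(\|\xi\|_{m_0}\|U\|_s+\|U\|_{m_0}\|\xi\|_s\big)$.
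\end{enumerate}
\end{lemma}

Part (i), \eqref{form} and Lemma \ref{spec} (i) give
\begin{equation}\label{Fb}
\|F[X]-\id\|_{m-1}\le C_m\|N^m\xi\|_V .
\end{equation}
Hence $F[X]$ is smooth on $\overline B$ for every smooth embedding $X$. By \eqref{Euler}, $(\nabla X)^TF[X]$ is a gradient, so $\cC(X,F[X])=0$. Since $\cC(\pa_tX,\pa_tX)=0$, smooth solutions of \eqref{Lag} obey Kelvin's law
\begin{equation}\label{Kelvin}
\cC(X,\pa_tX)=e^{-\gamma t}\,\cC(X_0,U_0).
\end{equation}

We state the energy estimate for a more general equation, which will also be used in Section \ref{S4}. Let $Y(t)=\id+\xi(t)$ be a smooth curve in $\cU$, with $v=\pa_tY$, such that
\begin{equation}\label{gen}
\pa_tv+b(t)v=\kappa(t)\big(F[Y]-\id+f\big),\qquad \kappa>0 .
\end{equation}
With $\eta:=N^m\xi$, define
\[
\cH_m:=\kappa^{-1}\|v\|_m^2+\la L_Y\eta,\eta\ra+C_*\big(\|\eta\|^2+\|\cC(Y,\eta)\|_V^2\big).
\]
By Lemma \ref{Korn}, $\cH_m-\kappa^{-1}\|v\|_m^2\approx\|\eta\|_V^2$, uniformly in $m$.

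\begin{lemma}\label{energy}
For $m\ge2$, and with $C$ independent of $m$,
\begin{align*}
\frac{d}{dt}\cH_m+\Big(2b+\frac{\kappa'}\kappa\Big)\frac{\|v\|_m^2}{\kappa}
&\le2\la N^mf,N^mv\ra+C\big(\|v\|_m+\|N^m\cC(Y,v)\|_V\big)\|\eta\|_V\\
&\quad+C_m\big(\|\xi\|\|v\|_m+\|v\|\|\eta\|_V+\|v\|_{m_0}\|\eta\|_V^2\big).
\end{align*}
\end{lemma}
\begin{proof}
Let $r_1$ and $r_2$ be the expressions estimated in Lemma \ref{comm} (i) and (ii), with $X=Y$ and $U=v$. The terms $\pm2\la L_Y\eta,\pa_t\eta\ra$ cancel, and the left-hand side equals
\[
2\la N^mf+r_1,N^mv\ra+\la(\pa_tL_Y)\eta,\eta\ra+2C_*\la\eta,N^mv\ra+2C_*\la\cC(Y,\eta),\pa_t\cC(Y,\eta)\ra_V .
\]
The second term is $O(\|v\|_{m_0}\|\eta\|_V^2)$ by \eqref{form}. By \eqref{anti},
\[
\pa_t\cC(Y,\eta)=N^m\cC(Y,v)+2\,\cC(v,\eta)-r_2,\qquad \|\cC(v,\eta)\|_V\ls\|v\|_{m_0}\|\eta\|_V .
\]
Since $s<m$, splitting at a large degree that depends on $m$ gives
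\[
\|r_1\|\le\|\eta\|_V+C_m\|\xi\|,\qquad \|r_2\|_V\le\|v\|_m+C_m\|v\|+C_m\|v\|_{m_0}\|\eta\| .
\]
Inserting these bounds completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We solve \eqref{Lag}, taking $X_*=X_0$, $b=\gamma$ and $\kappa=1$. A plain Galerkin scheme would destroy \eqref{Kelvin}, so we penalize the error in that law.

\medskip
\noindent$\diamond$ (Approximate solutions) Fix $k\ge m_0$ and put $m=2k$. For large $n$, consider the ordinary differential equation in $\cP_n$
\[
\pa_t^2X+\gamma\pa_tX=S_nF[X]-G,\qquad (X,\pa_tX)|_{t=0}=(S_nX_0,S_nU_0).
\]
Here, with $v=\pa_tX$, the penalty $G\in\cP_n$ is defined by
\[
\la N^mG,\zeta\ra=\la N^m\Theta,\cC(X,\zeta)\ra_V\quad\text{for all }\zeta\in\cP_n,\qquad \Theta:=\cC(X,v)-e^{-\gamma t}\cC(S_nX_0,S_nU_0).
\]
Let $H_0$ be an upper bound for $\cH_{m_0}(0)$, uniform in $n$, and put $M^2:=2H_0+5$. Let $T_n$ be the largest time in $[0,1]$ up to which $X\in\cU$ and $\|v\|_{m_0}\le M$. We work on $[0,T_n]$. Constants may depend on the data, but not on $n$.

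Equation \eqref{gen} holds with $f=\id+E$, where $E:=(S_n-I)F[X]-G$. The first term of $E$ is orthogonal to $\cP_n$. By Lemma \ref{comm} (ii) and \eqref{anti},
\[
\|\cC(X,N^mv)-N^m\Theta\|_V^2\le C_m(1+\cH_m).
\]
Hence
\[
2\la N^mE,N^mv\ra=-2\la N^m\Theta,\cC(X,N^mv)\ra_V\le-\tfrac32\|N^m\Theta\|_V^2+C_m(1+\cH_m),
\]
and Lemma \ref{energy} gives $\cH_m'+\|N^m\Theta\|_V^2\le C_m(1+\cH_m)$. So $\cH_m$ and $\int_0^{T_n}\|N^m\Theta\|_V^2\,dt$ are bounded uniformly in $n$. By \eqref{Fb}, it follows that $\|(S_n-I)F[X]\|_k\le C_m/n$.

On the other hand, $\pa_t\Theta+\gamma\Theta=\cC(X,E)$ and $\Theta(0)=0$. We take the $V$-inner product with $N^m\Theta$ and use the definition of $G$ with $\zeta=G$:
\[
\frac12\frac d{dt}\|N^k\Theta\|_V^2+\|G\|_k^2\le\frac{C_m}{n}\|N^m\Theta\|_V .
\]
We can therefore choose $n=n_k\ge k$ so that
\begin{equation}\label{err}
\sup_{[0,T_n]}\|N^k\Theta\|_V^2+\int_0^{T_n}\|E\|_k^2\,dt\le\frac1k .
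\end{equation}

\noindent$\diamond$ (Passage to the limit) Let $X^k$ be the solution just selected. For $m_0\le j\le k$, Lemma \ref{energy} and \eqref{err} give
\[
\cH_j'\le C_j(1+\cH_j)+\|E\|_k^2,\qquad\text{so that}\qquad 1+\cH_j(t)\le e^{C_jt}\big(2+\cH_j(0)\big),
\]
where $C_j$ no longer depends on $k$. Choose $T\in(0,1)$ with $e^{C_{m_0}T}\le2$ and $MT\le\delta_*/2$. For large $k$ and $t\le\min\{T,T_{n_k}\}$ we then have $\|v\|_{m_0}<M$ and $\|X^k-X_0\|_{m_0}<\delta_*$. Hence $T_{n_k}\ge T$.

On $[0,T]$, both $X^k$ and $\pa_tX^k$ are bounded in every norm $\|\cdot\|_j$, and so is $\pa_t^2X^k$ in $L^2(0,T)$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^1([0,T];C^\infty(\overline B))$. By \eqref{err}, its limit $X$ solves \eqref{Lag}.

If $X$ is $C^r$ in time with values in $C^\infty(\overline B)$, then $F[X]$ is $C^r$ for the norm $\|\cdot\|_{-1}$, by its definition, and is bounded in every $\|\cdot\|_j$. By interpolation it is $C^{r-1}$ with values in $C^\infty(\overline B)$, and so $X$ is $C^{r+1}$. Thus $X$ is smooth. The assertion about $\nabla K\star\rho$ follows from \eqref{Euler} and \eqref{Fb}.

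\medskip
\noindent$\diamond$ (Uniqueness) Let $X$ and $\tilde X$ be smooth solutions with the same data. It suffices to show that they agree on a short interval, on which both lie in the convex set $\cU$. The difference $Z=X-\tilde X$ satisfies
\[
\pa_t^2Z+\gamma\pa_tZ+\bar LZ=0,\qquad \bar L:=\int_0^1L_{\tilde X+\theta Z}\,d\theta .
\]
By \eqref{Kelvin} and \eqref{anti}, $\pa_t\cC(X,Z)=\cC(\pa_tX+\pa_t\tilde X,Z)$. By Lemma \ref{Korn}, the quantity
\[
\cH:=\|\pa_tZ\|^2+\la\bar LZ,Z\ra+C_*\big(\|Z\|^2+\|\cC(X,Z)\|_V^2\big)
\]
is comparable to $\|\pa_tZ\|^2+\|Z\|_V^2$. Then \eqref{form} and \eqref{anti} give $\cH'\le C\cH$. Since $\cH(0)=0$, we conclude that $Z=0$. \qed

\section{Global existence and large-time behavior}\label{S4}

\subsection{Rescaling and growth of the higher norms}
We write $X=R(t)Y$, with the following choices.
\begin{itemize}
\item If $\gamma=1$, then $R''+R'=R^{-\alpha-1}$ with $(R,R')(0)=(R_0,R_1)$. We put $\tau:=1+t$ and $X_*:=\id$.
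\item If $\gamma=0$, then $R=\tau:=1+\Lambda t$ with $\Lambda\ge1$. We put $X_*:=X_0$.
\end{itemize}
With $\xi=Y-\id$ and $v=\pa_tY$, equation \eqref{Lag} becomes
\begin{equation}\label{resc}
\pa_tv+bv=\kappa\big(F[Y]-\gamma Y\big),\qquad b:=\gamma+\frac{2R'}R,\qquad \kappa:=R^{-\alpha-2}.
\end{equation}
This is \eqref{gen} with $f=-\xi$ if $\gamma=1$, and $f=\id$ if $\gamma=0$. Since $\cC(Y,Y)=0$, Kelvin's law becomes
\begin{equation}\label{Kel2}
\pa_t\big(R^2e^{\gamma t}\,\cC(Y,v)\big)=0 .
\end{equation}

We need the behavior of $R$ when $\gamma=1$. The quantity $\frac12R'^2+\frac1\alpha R^{-\alpha}$ is nonincreasing. So $R$ is global and bounded away from zero, and $R'$ is bounded. Since $(R+R')'=R^{-\alpha-1}$, the increasing function $R+R'$ cannot be bounded, and hence $R\to\infty$. The function $y:=R^{\alpha+1}R'$ solves $y'=1-y+(\alpha+1)yR'/R$, so $y\to1$. Then $(R^{\alpha+2})'=(\alpha+2)y$ gives $R'/R=\kappa y=O(1/t)$, and the equation for $y$ gives $y=1+O(1/t)$. Consequently, as $t\to\infty$,
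\begin{equation}\label{ODE}
t\kappa\to\frac1{\alpha+2},\qquad \frac{tR'}R\to\frac1{\alpha+2},\qquad \frac{R''}R=O(t^{-2}),\qquad \frac R{\bar R},\ \frac{R'}{\bar R'}=1+O\Big(\frac{\log t}t\Big).
\end{equation}

The point of the next lemma is that the exponent of growth does not depend on $m$. Put
\[
I_m:=\big(\|\xi\|_{m+1}+\|v\|_m+\|N^m\cC(Y,v)\|_V\big)\big|_{t=0}.
\]

\begin{lemma}\label{growth}
Let $Y$ be a smooth solution of \eqref{resc} on $[0,T)$ with values in $\cU$, and suppose that $\int_0^T\|v\|_{m_0}dt\le1$. Then, for $m\ge m_0$,
\[
\|v(t)\|_m\le C_m\,\tau^{C_0}\Big(I_m+1-\gamma+\int_0^T\|v\|\,dt'\Big).
\]
The constants do not depend on $T$ or $\Lambda$, and $C_0$ does not depend on $m$.
\end{lemma}
\begin{proof}
In both cases $2b+\kappa'/\kappa\ge2\gamma-C\tau'/\tau$. Also $\|N^m\cC(Y,v)\|_V\le CI_m\tau^{-2}$ by \eqref{Kel2}. We have $\kappa\le C\tau'/\tau$ if $\gamma=1$, and $\kappa^{1/2}\le\tau'/\tau$ if $\gamma=0$. So, for every $W\ge0$,
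\[
W\|v\|_m\le\gamma\kappa^{-1}\|v\|_m^2+C\frac{\tau'}\tau(\cH_m+W^2).
\]
We use this in Lemma \ref{energy} with $W=C\|\eta\|_V+C_m(\|\xi\|+1-\gamma)$ and obtain
\[
\cH_m'\le\Big(C_0\frac{\tau'}\tau+C_m\|v\|_{m_0}\Big)\cH_m+C_m\big(\|v\|+I_m\tau^{-2}\big)\cH_m^{1/2}+C_m\frac{\tau'}\tau\big(\|\xi\|+1-\gamma\big)^2,
\]
where we may take $C_0\ge1$. Now $\|\xi\|\le I_m+\int_0^T\|v\|\,dt$, $\cH_m(0)\ls I_m^2$ and $\|v\|_m^2\ls\cH_m$. The claim follows from Gr\"onwall's lemma.
\end{proof}

We will combine this with the interpolation inequality
\begin{equation}\label{interp}
\|v\|_j\le\|v\|^{1-j/m}\|v\|_m^{j/m}.
\end{equation}
Since $m$ can be arbitrarily large, algebraic decay of $\|v\|$ passes to each $\|v\|_j$ with an arbitrarily small loss in the exponent. We also note a continuation principle. If $Y$ stays in $\cU$ and every $\|v\|_j$ is bounded on a finite interval $[0,T)$, then by \eqref{resc} and \eqref{Fb} the pair $(Y,v)$ has a smooth limit at $T$. Theorem \ref{T1} then extends the solution beyond $T$.

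\subsection{Damped case: convergence to the Barenblatt profile}
Let $\gamma=1$. We first prove the low-order decay by means of a cross term, as in \cite{CJ}.

\begin{proposition}\label{decay}
For each $0<\beta<\frac2{d+2}$ there is $\delta_\beta\in(0,\delta_*]$ with the following property. Let $Y$ be a smooth solution of \eqref{resc} on $[t_1,T)$ with $\int v\,\omega\,da=0$ and $\|\xi\|_{m_0}+\|v\|_{m_0}\le\delta_\beta$. Then, with $C$ independent of $Y$ and $T$,
\[
\|v(t)\|\le C(1+t)^{-1-\beta}\big(\|v(t_1)\|_V+\|\pa_tv(t_1)\|\big).
\]
\end{proposition}
\begin{proof}
Differentiating \eqref{resc} in time gives
\begin{equation}\label{diff}
\pa_t^2v+(1+c_1)\pa_tv+c_2v+\kappa(I+L_Y)v=0,\qquad c_1:=(\alpha+4)\frac{R'}R,\quad c_2:=b'-b\frac{\kappa'}\kappa .
\end{equation}
By \eqref{ODE}, $c_1=O(1/t)$, $tc_2\to1$ and $t\kappa\lambda_*\to\frac2{d+2}$. Fix $\vartheta\in(0,\frac14)$ with
\begin{equation}\label{theta}
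(1+\beta)(1+2\vartheta)<1+(1-2\vartheta)^2\frac2{d+2}.
\end{equation}

By \eqref{Kel2}, $\|\cC(Y,v)\|_V\le W(t):=Ce^{-t}\|v(t_1)\|_V$. Since $Qv=\cC(Y,v)-\cC(\xi,v)$, it follows that $\|Qv\|_V\le W+C\delta_\beta\|v\|_V$. Lemma \ref{spec} (iii) gives
\[
\la Av,v\ra\ge(1-\vartheta)\lambda_*\|v\|^2+2c\vartheta\|v\|_V^2-C\|Qv\|_V^2 .
\]
Hence, by \eqref{form}, for $C_1$ large and $\delta_\beta$ small,
\begin{equation}\label{coer}
\cA:=\la(I+L_Y)v,v\ra+C_1W^2\ge(1-\vartheta)\lambda_*\|v\|^2+c\vartheta\|v\|_V^2 .
\end{equation}
We now introduce the perturbed energy
\[
\cE:=\|\pa_tv\|^2+\la v,\pa_tv\ra+\tfrac12\|v\|^2+\kappa\cA\approx\|\pa_tv\|^2+\|v\|^2+\kappa\cA .
\]
By \eqref{resc}, its cross term pairs the velocity with the force. Testing \eqref{diff} with $2\pa_tv+v$ and using $W'=-W$, we find
\[
\cE'+\|\pa_tv\|^2+c_2\|v\|^2+\kappa\cA\le\kappa'\cA+\kappa\la(\pa_tL_Y)v,v\ra-c_1\la\pa_tv,2\pa_tv+v\ra-2c_2\la v,\pa_tv\ra .
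\]
For small $\delta_\beta$, the second term on the right is at most $\vartheta\kappa\cA$, by \eqref{form} and \eqref{coer}. In particular $\cE'\le C\cE$ on bounded time intervals.

For large $t$ we have $\kappa'<0$, and the last two terms are at most $\frac12\|\pa_tv\|^2+Ct^{-2}\|v\|^2$. Applying \eqref{coer} to $(1-2\vartheta)\kappa\cA$ and using \eqref{theta}, we obtain
\[
\cE'+\frac12\|\pa_tv\|^2+\frac{(1+\beta)(1+2\vartheta)}t\|v\|^2+\vartheta\kappa\cA\le0 .
\]
Since $\cE\le C_\vartheta\|\pa_tv\|^2+(\frac12+\vartheta)\|v\|^2+\kappa\cA$, this gives $\cE'+2(1+\beta)t^{-1}\cE\le0$ after a time that depends only on $\beta$ and $R$. Integration completes the proof.
\end{proof}

\subsubsection{Proof of Theorem \ref{T2} (i)}
The center of mass $x_c(t)$ satisfies $x_c''+x_c'=0$, so it converges exponentially to a point $x_\infty$. Since $X-x_c$ also solves \eqref{Lag}, we may assume $x_c=0$. Then $\int v\,\omega\,da=0$.

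\medskip
\noindent$\diamond$ (Global existence) Let $\beta_0=\frac1{d+2}$ and $\delta=\min\{\delta_{\beta_0},1\}$. Consider an interval $[0,T)$ on which
\begin{equation}\label{boot}
\|\xi\|_{m_0}+\|v\|_{m_0}+\int_0^t\|v\|_{m_0}\,dt'\le\delta .
\end{equation}
By \eqref{resc} and \eqref{Fb}, $\|\pa_tv(0)\|\ls I_{m_0}$. Proposition \ref{decay} gives $\|v\|\ls I_{m_0}\tau^{-1-\beta_0}$, and then Lemma \ref{growth} gives $\|v\|_m\le C_mI_m\tau^{C_0}$. By \eqref{interp}, for each $j$ there is $m(j)\ge m_0$ such that
\begin{equation}\label{alldec}
\|v\|_j\le C_jI_{m(j)}\,\tau^{-1-\beta_0/2}.
\end{equation}
Choose $k_0$ so large that $I_{m(m_0)}\le C\varepsilon_0$ for $\varepsilon_0\le1$. For small $\varepsilon_0$, \eqref{alldec} improves \eqref{boot} to the bound $\delta/2$. By continuity, \eqref{boot} and \eqref{alldec} hold as long as the solution exists. So the solution is global, and $Y$ converges in $C^\infty(\overline B)$ to an embedding $Y_\infty$.

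\medskip
\noindent$\diamond$ (Identification of the limit) The time integral of the left-hand side of \eqref{resc} is bounded, whereas $\int_0^\infty\kappa\,dt=\infty$. Hence $F[Y_\infty]=Y_\infty$. This means that $\rho_\infty:=(Y_\infty)_\#\omega$ satisfies $\nabla K\star\rho_\infty=-x$ in $\Omega_\infty:=Y_\infty(B)$.

Suppose that a function $h$ vanishes outside $\Omega_\infty$, satisfies $|h|\ls\operatorname{dist}(\cdot,\pa\Omega_\infty)^{\mu-1}$, and has $K\star h=0$ in $\Omega_\infty$. Then $h=0$. Indeed, $K\star|h|$ is bounded on $\Omega_\infty$, by Lemma \ref{DKK} with $\sigma=\mu-1$, $n=l=0$ and a bi-Lipschitz change of variables. So the integral $\iint K(x-x')h(x)h(x')\,dx\,dx'=0$ converges absolutely. As $K$ is a positive superposition of Gaussians, this forces $h=0$.

Taking $h=(x_i\pa_j-x_j\pa_i)\rho_\infty$ shows that $\rho_\infty$ is radial. So $\Omega_\infty$ is a centered ball, say of radius $\varrho$. Taking $h=\pa_j\big(\rho_\infty-c_\omega(\varrho^2-|x|^2)_+^\mu\big)$ and comparing masses, we find $\varrho=1$ and $\rho_\infty=\omega$.

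\medskip
\noindent$\diamond$ (Rate of convergence) Since $Y_\infty$ preserves $\omega$, the map $Y\circ Y_\infty^{-1}$ also solves \eqref{resc}. It tends to $\id$ in $C^\infty(\overline B)$, its velocity tends to zero in the same sense, and $\|v\circ Y_\infty^{-1}\|=\|v\|$. So Proposition \ref{decay} applies to it for any $\beta<\frac2{d+2}$, once $t_1$ is large. Together with Lemma \ref{growth} and \eqref{interp}, this gives
\[
(1+t)\|v\|_{C^k}+\|Y-Y_\infty\|_{C^k}\le C_{k,\beta}(1+t)^{-\beta}
\]
for all $k$ and all $\beta<\frac2{d+2}$. Since $X=RY$ and $\pa_tX=R'Y+Rv$, the assertion follows from \eqref{ODE}. \qed

\subsection{Undamped case: proof of Theorem \ref{T2} (ii)}
Here $Y(0)=X_0$ and $v(0)=u_0\circ X_0$, so $I_m$ does not depend on $\Lambda$. Let $\delta=\min\{\delta_*,1\}$, and consider an interval on which $\int_0^t\|v\|_{m_0}dt'\le\delta$. There $Y\in\cU$, and $\|F[Y]\|\le C$ by \eqref{Fb}. Equation \eqref{resc} reads $\pa_t(\tau^2v)=\tau^{-\alpha}F[Y]$. Hence $\|v\|\le C\tau^{-1-\beta}$ with $\beta=\min\{\alpha,\frac12\}$. Lemma \ref{growth} and \eqref{interp} now give
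\[
\|v\|_j\le C_j\tau^{-1-\beta/2},\qquad \int_0^t\|v\|_j\,dt'\le\frac{C_j}\Lambda
\]
for every $j$, with constants independent of $\Lambda$. For large $\Lambda$ this improves the assumed bound to $\delta/2$. So the solution is global, and the remaining assertions follow from the last display. \qed

\appendix
\section{Proof of Lemma \ref{comm}}\label{A}

(i) Let $\cK\in C_c^\infty(\R^d)$ be an even function which equals $K$ near the values of $D\id$ and of all $DX$, $X\in\cU$. By \eqref{Markov}, the functions $D\id$ and $DS_hX$, for $X\in\cU$ and $h\ge0$, take their values in a fixed cube centered at the origin. Truncating the Chebyshev expansion of $\cK$ on this cube gives even polynomials $\cK_k$ of degree at most $k$ such that
\begin{equation}\label{Jack}
\|\cK-\cK_k\|_{C^2}\le C_r(1+k)^{-r}\qquad\text{on the cube, for every }r.
\end{equation}

We first claim that
\begin{equation}\label{diag}
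|\la L_X\Pi_jf,\Pi_ng\ra|\ls(1+|n-j|)^{-4}[\Pi_jf][\Pi_ng].
\end{equation}
By symmetry and \eqref{form}, we may assume that $q:=n-j-1\ge1$. Put $h=\lfloor q^{4/5}\rfloor$, $k=\lfloor q^{1/5}\rfloor$ and $M=\nabla^2\cK_{k+2}(DS_hX)$. Each entry of $M$ is a linear combination of products of an even number, at most $k$, of components of $DS_hX$. Since $hk+j<n$, Lemma \ref{band} gives $\int MD\Pi_jf\cdot D\Pi_ng\,d\nu=0$. By \eqref{Markov} and \eqref{Jack},
\[
\|\nabla^2K(DX)-M\|_{L^\infty}\ls h^{-5}+k^{-20}\ls q^{-4}.
\]
This proves \eqref{diag}.

From now on constants may depend on $m$. Put $x_j:=(1+j)^s[\Pi_j\xi]$, so that $\|x\|_{\ell^2}\le\|N^s\xi\|_V$. Let $r_1:=N^m(F[X]-\id)+L_XN^m\xi$. Take $g=\Pi_ng$ with $\|g\|=1$; then $[g]\ls(1+n)^\mu$. By Young's inequality for sequences, it suffices to prove that
\begin{equation}\label{goal}
|\la r_1,g\ra|\ls(1+n)^{-3}\|x\|_{\ell^2}+\sum_j(1+|n-j|)^{-2}x_j .
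\end{equation}
For $n$ in a bounded range this follows from \eqref{diag} and $|\la F[X]-F[\id],g\ra|\ls[\xi][g]$. We may therefore assume that, with
\[
\epsilon:=\frac1{m+5},\qquad h:=\lfloor n^{1-\epsilon}\rfloor,\qquad k:=\lfloor n^\epsilon\rfloor,
\]
we have $1\le h<n/2$ and $k\ge2$.

Let $\zeta:=X-S_hX=\xi-S_h\xi$. Then $\|D\zeta\|_{L^\infty}\ls h^{-5}$ and $[\zeta]\le h^{-s}\|x\|_{\ell^2}$. Taylor's formula at $DX$ gives
\[
\la F[X]-\id+L_X\zeta,g\ra=-\int\big(\nabla\cK(DS_hX)-\nabla\cK(D\id)\big)\cdot Dg\,d\nu+O\big(\|D\zeta\|_{L^\infty}[\zeta][g]\big).
\]
The polynomial $\nabla\cK_k$ is odd of degree at most $k-1$, and $(k-1)h<n$. By Lemma \ref{band}, the integral is unchanged if $\cK$ is replaced by $\cK-\cK_k$. By \eqref{Jack} it is then $O(k^{-r}[\xi][g])$ for every $r$. Consequently
\[
(1+n)^m|\la F[X]-\id+L_X\zeta,g\ra|\ls n^{m+\mu}h^{-5-s}\|x\|_{\ell^2}\ls n^{-4+\epsilon(5+s)}\|x\|_{\ell^2}\le n^{-3}\|x\|_{\ell^2}.
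\]
What remains of $\la r_1,g\ra$ is
\[
\sum_j\big((1+j)^m-\mathbf 1_{\{j>h\}}(1+n)^m\big)\la L_X\Pi_j\xi,g\ra .
\]
By \eqref{diag}, this is bounded by a multiple of $\sum_jc_{n,j}x_j$, where
\[
c_{n,j}:=\big|(1+j)^m-\mathbf 1_{\{j>h\}}(1+n)^m\big|\,n^\mu(1+j)^{-s}(1+|n-j|)^{-4}.
\]
If $j\ge n/2$, the mean value theorem gives $c_{n,j}\ls(1+|n-j|)^{-3}$. If $h<j<n/2$, then $c_{n,j}\ls n^{m+\mu-4}h^{-s}\ls n^{-2}$. If $j\le h$, then $c_{n,j}\ls(1+j)^{1-\mu}n^{\mu-4}\ls n^{-3}$. This proves \eqref{goal}.

\medskip
(ii) Since $\cC(\id,U)=QU$ and $Q$ commutes with $N$, the expression to be estimated is $\sum_{k,n}r_{k,n}$, where
\[
r_{k,n}:=\big(N^m-(1+n)^m-(1+k)^m\big)\,\cC(\Pi_k\xi,\Pi_nU).
\]
Let $k\le n$. Multiplication by a polynomial of degree at most $k$ is symmetric and raises the degree by at most $k$. Hence $\Pi_jr_{k,n}=0$ unless $|j-n|\le k$. For such $j$,
\[
|(1+j)^m-(1+n)^m-(1+k)^m|\ls(1+k)(1+n)^{m-1}.
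\]
By Lemma \ref{spec} (i) and \eqref{Markov}, it follows that
\[
\|r_{k,n}\|_V\ls(1+k)(1+n)^s\|\nabla\Pi_k\xi\|_{L^\infty}\|\Pi_nU\|\ls(1+k)^{-5}\|\xi\|_{m_0}\|\Pi_nU\|_s .
\]
For fixed $k$, each degree $j$ occurs for at most $2k+1$ values of $n$. Therefore
\[
\Big\|\sum_k\sum_{n\ge k}r_{k,n}\Big\|_V\ls\sum_k(1+k)^{-9/2}\|\xi\|_{m_0}\|U\|_s\ls\|\xi\|_{m_0}\|U\|_s .
\]
For $k>n$ we use $\cC(\Pi_k\xi,\Pi_nU)=-\cC(\Pi_nU,\Pi_k\xi)$, so that the derivative again falls on the factor of lower degree. The same argument bounds this part of the sum by a multiple of $\|U\|_{m_0}\|\xi\|_s$. \qed

\end{document}
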